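# Non-normality of the smoothable component of the Hilbert scheme of points and of related orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the smoothable component of the Hilbert scheme of $d$ points in $\mathbb A^n$ is not normal for $n\ge 3$ and $d\ge 187$. For $n\ge 9$ this holds for all $d\ge 23$. The same conclusions follow for the principal component of the variety of commuting matrices, and for the orbit closure of the algebra $\mathbb C^d$. The proof collapses a line bundle onto a local model of the orbit closure and finds a disconnected fibre. A similar argument shows that secant varieties of Segre and Veronese varieties need be neither normal nor Cohen–Macaulay.

## Introduction

The Hilbert scheme $\operatorname{Hilb}^d(\mathbb A^n)$ is smooth and irreducible for $n\le 2$, by Fogarty [F68]. For $n\ge 3$ and large $d$ it is reducible, by Iarrobino [I72]. Its distinguished component is the *smoothable component* $R^d_n$, the closure of the set of reduced subschemes, taken with its reduced structure. It is a blow-up of the symmetric product of $\mathbb A^n$ (see [ES14]). Its singularities are those of an orbit closure, namely the closure of the orbit of the algebra $\mathbb C^d$ in the space of multiplication tables.

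Little is known about these singularities. Hu [Hu21] proved that $R^d_3$ is normal and Gorenstein for $d\le 7$. Haiman [H03] conjectured that $R^d_n$ is always Cohen–Macaulay, and Lee [Le10] disproved this for $R^9_8$. The pathologies found by Jelisiejew [J20] concern other components. To our knowledge it has remained open whether $R^d_n$ is always normal, with no counterexample in any dimension.

We prove that **$R^d_n$ is not normal, and not even unibranch, when $n\ge3$ and $d\ge187$, and also when $n\ge 9$ and $d\ge 23$**. So the smoothable components are all normal exactly when $n\le 2$.

Our approach has a parallel in the work of Kraśkiewicz and Weyman [KW12] on orbit closures in graded Lie algebras. They present an orbit closure as a proper birational image of the total space of a vector bundle, and decide normality from the direct image of the structure sheaf. We do the same with a line bundle attached to a grading. Its base is not homogeneous, so Bott's theorem is not available. Instead we examine the direct image by Stein factorization, which also enters the version of the technique in [LW19]. The problem becomes one of finding sets of points which the leading forms of their equations determine locally but not globally.

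Several other ingredients are classical. Passing to leading forms is an instance of the decomposition of Białynicki-Birula [BB73], and the limit algebras are of the kind used in [I72]. Our rigidity condition is a vanishing of deformations of negative weight, as in [P74] and [J19]. The interpolation basis in section 4 is that of [CY77].

We also treat the secant varieties of Segre and Veronese varieties, which are orbit closures when the vector spaces are large. Geramita [G96] and Oeding [O16] conjectured, for Veronese and Segre varieties respectively, that they are arithmetically Cohen–Macaulay. Some cases of small rank were proved in [LW07]. We show that both conjectures fail. The bad points are degenerate in the sense of [KW12, §4], that is, they come from smaller vector spaces.

Section 1 compares the Hilbert scheme with the orbit closure. Section 2 introduces the grading, and section 3 derives a criterion for non-normality. We apply it in dimension three in section 4 and in dimension nine in section 5. Section 6 deals with secant varieties. The last section collects the results.

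## §1. The smoothable component and the orbit closure of $\mathbb C^d$.

We work over $\mathbb C$. The *number of branches* of a variety $X$ at a point $x$ is the number of points of the normalization $N(X)$ lying over $x$. A point with more than one branch is not normal. Normalization commutes with smooth base change, so smooth morphisms preserve the number of branches.

Let $W$ be a vector space of dimension $d$. The multiplications on $W$ which make it isomorphic to the algebra $\mathbb C^d$ form a $GL(W)$-orbit $\mathcal O_d\subset S_2W^*\otimes W$. We write $C^d_n$ for the closure of the set of simultaneously diagonalizable $n$-tuples of $d\times d$ matrices.

**Proposition 1.1.** *Suppose $R^d_n$ has a point with $b$ branches. Then so does each of the following varieties:*

*a) $R^{d'}_{n'}$, for $d'\ge d$ and $n'\ge n$,*

*b) $\overline{\mathcal O_d}$,*

*c) $C^d_n$.*

*Proof.* A smooth morphism is open, so taking preimages under it commutes with taking closures. It also preserves reducedness of subschemes. In each case we give smooth morphisms under which the relevant open sets have the same preimage.

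a) The pairs $(Z,p)$ with $p\notin Z$ form a scheme which is smooth and surjective over $\operatorname{Hilb}^d(\mathbb A^n)$ and étale over $\operatorname{Hilb}^{d+1}(\mathbb A^n)$. The subschemes of $\mathbb A^{n+1}$ which embed in $\mathbb A^n$ under the projection form an open subscheme of $\operatorname{Hilb}^d(\mathbb A^{n+1})$. It is a vector bundle over $\operatorname{Hilb}^d(\mathbb A^n)$. In both cases reduced subschemes correspond to reduced subschemes.

b), c) Let $\mathcal F$ be the scheme of pairs consisting of $Z$ and a linear isomorphism $\mathbb C[Z]\cong W$. It is a principal $GL(W)$-bundle over the Hilbert scheme.

It is open in the product of $W^n$ with the scheme of commutative associative multiplications on $W$. The open condition is that the algebra has a unit and is generated by the $n$ vectors. It is also open in the product of $W$ with the scheme of commuting $n$-tuples, where the condition is that the vector is cyclic.

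The scheme $Z$ is reduced exactly when the multiplication lies in $\mathcal O_d$, and exactly when the $n$-tuple is diagonalizable with distinct joint eigenvalues. ∎

## §2. The grading by leading forms.

Let $S=\mathbb C[t_1,\dots,t_n]$. We write $S_j$ for the forms of degree $j$ and $S_{\le j}$ for the polynomials of degree at most $j$. A *homothety* is a map $p\mapsto v+\rho p$ of $\mathbb A^n$ with $\rho\ne0$. Translations are included.

**Definition 2.1.** A finite subscheme $Z\subset\mathbb A^n$ has *level $j$* if $S_{\le j-1}\to\mathbb C[Z]$ is injective and $S_{\le j}\to\mathbb C[Z]$ is surjective. We then put $J(Z)=I_Z\cap S_{\le j}$. The space of leading forms of the elements of $J(Z)$ is denoted by $L(Z)\subset S_j$.

Fix a reduced subscheme of level $j\ge1$ and length $d\ge2$, with space of leading forms $L$. Choose a complement $N$ to $L$ in $S_j$, and put $M=S_{\le j-1}\oplus N$.

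The subschemes for which $M\to\mathbb C[Z]$ is bijective form an open affine subscheme $\mathcal H$ of the Hilbert scheme. Its coordinate ring is generated by the coefficients $c_{\mu\nu}$ in the congruences
$$\mu\equiv\sum_\nu c_{\mu\nu}\,\nu \pmod{I_Z},$$
where $\mu$ is a monomial and $\nu$ runs through a homogeneous basis of $M$ (see [GLS07]).

Under the scaling action of $\mathbb C^*$ the function $c_{\mu\nu}$ has weight $\deg\mu-\deg\nu$. It is constant when $\deg\mu<j$. Hence $\mathbb C[\mathcal H]$ is non-negatively graded. The functions of weight zero record exactly the subspace $L(Z)$.

The space $M$ is stable under translations. So $\mathcal H\cong\mathcal H^0\times\mathbb A^n$, where $\mathcal H^0$ consists of the subschemes with barycentre $0$. Accordingly
$$R^d_n\cap\mathcal H\cong X\times\mathbb A^n,\qquad X=\operatorname{Spec}B,$$
where $B=\bigoplus_{i\ge0}B_i$ is a finitely generated graded domain.

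The fixed locus of $\mathbb C^*$ in $X$ is $Y=\operatorname{Spec}B_0$. The retraction $X\to Y$ sends a subscheme with $L(Z)=L$ to
$$Z_L=\operatorname{Spec}S/(L,S_{j+1}).$$
In particular $Z_L$ is smoothable. We put $V=\operatorname{Proj}B=(X\setminus Y)/\mathbb C^*$, and write $V_y$ for the fibre of $V$ over $y\in Y$.

**Definition 2.2.** Let $\Delta$ be a reduced subscheme of level $j$. A family of vectors $(v_p)_{p\in\Delta}$ is *admissible* if for every $f\in J(\Delta)$ there is $g\in S_{\le j-1}$ such that
$$df_p(v_p)+g(p)=0\quad\text{for all }p\in\Delta .$$
We call $\Delta$ *rigid* if every admissible family has the form $v_p=v+\rho p$, with $v\in\mathbb C^n$ and $\rho\in\mathbb C$.

**Proposition 2.3.** *Let $\Delta\in\mathcal H$ be rigid, with $L(\Delta)=L$. Then its translate with barycentre $0$ defines an isolated point of $V_y$, where $y=Z_L$.*

*Proof.* Let $F\subset\mathcal H$ be the fibre of $Z\mapsto L(Z)$ over $L$. A tangent vector to the Hilbert scheme at $\Delta$ is a family $(v_p)$. It is tangent to $F$ exactly when each $f\in J(\Delta)$ lifts to a polynomial $f+\varepsilon g$, with $\deg g<j$, which vanishes at the points $p+\varepsilon v_p$. This says that the family is admissible.

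So the tangent space of $F$ at $\Delta$ has dimension at most $n+1$. On the other hand $F$ contains the orbit of $\Delta$ under homotheties. This orbit has dimension $n+1$, since $d\ge2$. Therefore $F$ is smooth along the orbit, and the orbit is open in $F$.

Intersecting with $X$, we see that the $\mathbb C^*$-orbit of the centred translate is open in the fibre of $X\to Y$. Its image in $V_y$ is then an open point. ∎

## §3. Collapsing a line bundle.

**Theorem 3.1.** *Let $B=\bigoplus_{i\ge0}B_i$ be a finitely generated graded domain with $B\neq B_0$, and define $X$, $Y$, $V$ as above. For $y\in Y$, the number of branches of $X$ at $y$ is at least the number of connected components of $V_y$.*

*Proof.* Choose $s$ such that $B'=\bigoplus_iB_{si}$ is generated over $B_0$ by elements of $B_s$, say by $m$ of them. They give embeddings
$$X'=\operatorname{Spec}B'\subset Y\times\mathbb A^m,\qquad V\subset Y\times\mathbb P^{m-1}.$$
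Let $\mathcal Z$ be the total space of the tautological line bundle on $V$. We obtain the diagram
$$\begin{matrix}\mathcal Z&\subset&V\times\mathbb A^m\\ \downarrow{\scriptstyle q}&&\downarrow\\ X'&\subset&Y\times\mathbb A^m.\end{matrix}$$
The map $q$ is projective, and it is an isomorphism over $X'\setminus Y$. Its fibre over $y$ is $V_y$.

Since $\mathcal Z$ is integral, $q_*\mathcal O_{\mathcal Z}$ is a finite algebra contained in the normalization of $\mathcal O_{X'}$. By Stein factorization, the points of $\operatorname{Spec}q_*\mathcal O_{\mathcal Z}$ over $y$ correspond to the connected components of $V_y$. The maps
$$N(X)\to N(X')\to\operatorname{Spec}q_*\mathcal O_{\mathcal Z}$$
are finite and surjective. Finally, $y$ is the only point of $X$ lying over $y\in X'$. ∎

Combining this with Proposition 2.3 gives our criterion.

**Theorem 3.2.** *Let $\Delta_1,\dots,\Delta_b$ be sets of $d\ge2$ points of level $j$ in $\mathbb A^n$. Assume that*

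*a) they have the same space of leading forms $L$,*

*b) each of them is rigid,*

*c) no two of them differ by a homothety.*

*Then $R^d_n$ has at least $b$ branches at $Z_L$.*

*Proof.* The sets give $b$ distinct isolated points of $V_y$, where $y=Z_L$. ∎

## §4. The case $n=3$. Eleven planes.

### 4.1. The configuration.

We use eleven planes $H_a=\{h_a=0\}$, with $h_a\in S_{\le1}$ and $0\le a\le10$.

Fix $h_0$ and three non-collinear points $o_1,o_2,o_3\in H_0$. Evaluation at $o_s$ is a linear functional $\xi_s$ on the four-dimensional space $S_{\le1}$. Let $Q\subset S_{\le 1}$ be the quadric
$$\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1=0 .$$
It has rank three, so it is irreducible. Its vertex is the line $\mathbb Ch_0$.

For $1\le b\le10$ choose a non-constant $h_b\in Q$ and two points $x_b,x_b'\in H_b$. These choices form an irreducible variety $T$. We also put $x_0=o_1$ and $x_0'=o_2$.

**Proposition 4.1.** *A general element of $T$ has the following properties. In b) and c) the index $i$ is arbitrary, and $x=x_i$, $x'=x_i'$.*

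*a) Any three of the planes meet in exactly one point, and no four meet. The points $x_b$, $x_b'$, $o_3$ are distinct, and each lies on only one of the planes.*

*b) For $b\neq i$ and $c\ne i,b$ let*
$$\alpha_b(c)=\frac{r_b\,h_c(x)+r_b'\,h_c(x')}{h_c(x_b)}+\frac{s_b\,h_c(x)+s_b'\,h_c(x')}{h_c(x_b')},$$
*where $r_b,r_b',s_b,s_b'$ are scalars. Suppose there is a scalar $\kappa$ such that*
$$\alpha_b(c)+\alpha_c(b)=\kappa\quad\text{for all distinct } b,c\ne i .$$
*Then $\kappa$ and all the $r_b,r_b',s_b,s_b'$ vanish.*

*c) Let $\theta$ be a linear functional on $S_{\le1}$, and let $\mu,\mu'$ be scalars. If*
$$\theta(h_b)+\mu\,\frac{h_b(x)^2}{h_b(x')}+\mu'\,\frac{h_b(x')^2}{h_b(x)}=0\quad\text{for all }b\ne i,$$
*then $\theta=0$ and $\mu=\mu'=0$.*

*Proof.* Part a) holds because $Q$ is irreducible and lies in no hyperplane. Where a) holds, b) and c) are conditions of maximal rank, so they are open. Since $T$ is irreducible, it is enough to satisfy each of them separately for each $i$.

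Put $K=\{1,\dots,10\}\setminus\{i\}$. If $i\ne0$ we first fix general $h_i,x,x'$. Let $\ell,\ell'$ be the evaluations at $x,x'$. We then choose the $h_c$, $c\in K$, general in $Q$. There are at least nine of them. So any list of at most nine linearly independent rational functions on $Q$ remains independent on these points.

*Part c).* It suffices to show that an identity
$$\ell\ell'\theta+\mu\ell^3+\mu'\ell'^3=0\quad\text{on }Q$$
is trivial. The quadric $Q\cap\{\ell=0\}$ has rank three if $i\ne0$, because then $\ell(h_0)\ne0$. It has rank two if $i=0$. In both cases it spans the hyperplane $\{\ell=0\}$, so $\ell'$ does not vanish on it identically. Thus $\mu'=0$. In the same way $\mu=0$, and then $\theta=0$.

*Part b).* By the general choices made so far,
$$h_c(x)h_{c'}(x')\ne h_{c'}(x)h_c(x')\quad\text{for distinct }c,c'\in K.\tag{1}$$
The points $x_b,x_b'$ with $b\in K$ are still free, and we let them degenerate.

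Identify $K$ with a cyclic group. Its order is $10$ if $i=0$ and $9$ otherwise. For $b\in K$ define $x_b,x_b'\in H_b$ by
$$h_{b+1}(x_b)=h_{b+2}(x_b)=\varepsilon,\qquad h_{b+3}(x_b')=h_{b+4}(x_b')=\varepsilon,$$
with addition taken in $K$. Replace the four coefficients of $\alpha_b$ by their multiples by $\varepsilon$. The linear system then has a limit as $\varepsilon\to0$. It suffices to show that the limit system has only the zero solution.

In the limit, $\alpha_b$ vanishes outside $\{b+1,\dots,b+4\}\subset K$ for each $b\in K$. By (1), its values on this set determine its four coefficients.

We first show that $\kappa=0$. If $i=0$, the pair $\{b,b+5\}$ gives this at once. If $i\ne0$, we use the pairs formed by the index of $H_0$ and an index $c\in K$. They give
$$\frac{A(h_c)}{\xi_1(h_c)}+\frac{A'(h_c)}{\xi_2(h_c)}=\kappa\qquad(c\in K),$$
where $A=r_0\ell+r_0'\ell'$ and $A'=s_0\ell+s_0'\ell'$. So we need the five functions $1,\ \ell/\xi_1,\ \ell'/\xi_1,\ \ell/\xi_2,\ \ell'/\xi_2$ to be independent on $Q$.

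A relation among them says that $A\xi_2+A'\xi_1-\kappa\xi_1\xi_2$ is a scalar multiple of the equation of $Q$. Reducing modulo $\xi_1$ and modulo $\xi_2$ gives
$$A\in\langle\xi_1,\xi_3\rangle,\qquad A'\in\langle\xi_2,\xi_3\rangle .$$
The line $xx'$ is a general line in $H_i$, so it is skew to the lines $o_1o_3$ and $o_2o_3$. Hence $A=A'=0$ and $\kappa=0$. This proves the independence. Thus for $i\neq0$ both $\kappa$ and the coefficients of $\alpha_0$ vanish.

Now let $b\in K$ and $c\in\{b+1,\dots,b+4\}$. Since $|K|\ge9$, we have $b\notin\{c+1,\dots,c+4\}$. So $\alpha_c(b)=0$, and therefore $\alpha_b(c)=0$. All the remaining coefficients vanish. ∎

The equation of $Q$ is symmetric in $o_1,o_2,o_3$. We fix an element of $T$ for which Proposition 4.1 holds with $\{x_0,x_0'\}$ equal to any two of these three points.

Let $\Gamma$ be the set of the $165$ points $p_{abc}=H_a\cap H_b\cap H_c$. We consider the set of $187$ points
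$$\Delta=\Gamma\cup\{x_b,x_b'\mid 0\le b\le10\}.$$

### 4.2. The equations.

Put
$$P=\prod_ah_a,\qquad P_a=\frac P{h_a},\qquad f_{ab}=\frac P{h_ah_b},\qquad g_{abc}=\frac P{h_ah_bh_c}.$$
The polynomial $g_{abc}$ has degree $8$. It vanishes at every point of $\Gamma$ except $p_{abc}$. As $\dim S_{\le8}=165$, the restriction $S_{\le8}\to\mathbb C[\Gamma]$ is bijective.

The $55$ polynomials $f_{ab}$ have degree $9$ and vanish on $\Gamma$. They are independent, because $f_{ab}$ is the only one not vanishing on the line $H_a\cap H_b$. As $\dim S_{\le 9}=220$, they form a basis of $I_\Gamma\cap S_{\le9}$.

For a point $x$ put $\Phi(x)=(f_{ab}(x))\in\mathbb C^{55}$. If $x$ lies on $H_i$ and on no other plane, then
$$f_{ib}(x)=\frac{P_i(x)}{h_b(x)},\qquad f_{bc}(x)=0\qquad(b,c\ne i).\tag{2}$$
Let $\Sigma\subset\mathbb C^{55}$ be the span of the $22$ vectors $\Phi(x_b),\Phi(x_b')$. By (2), its elements are the vectors with entries
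$$z_b(c)+z_c(b),\qquad\text{where}\quad z_b(c)=\frac{\lambda_b}{h_c(x_b)}+\frac{\lambda_b'}{h_c(x_b')}\tag{3}$$
for scalars $\lambda_b,\lambda_b'$. The space $I_\Delta\cap S_{\le9}$ is the annihilator of $\Sigma$.

**Proposition 4.2.** *a) The set $\Delta$ has level $9$.*

*b) The set $\Delta$ is rigid.*

*Proof.* a) We must show that the $22$ vectors are independent. Suppose all the entries (3) vanish. Apply Proposition 4.1 b) to $\alpha_b(c)=h_b(x_i)h_c(x_i)z_b(c)$. It gives $\lambda_b=\lambda_b'=0$ for $b\ne i$, and $i$ is arbitrary.

b) Let $(v_p)$ be admissible. For distinct $a,b,c$ put
$$u^a_{bc}=-dh_a(v_{p_{abc}}),\qquad\qquad G_{bc}=\sum_{a\ne b,c}u^a_{bc}\,g_{abc}.$$
The polynomial $f_{bc}$ is singular at all points of $\Gamma$ other than the points $p_{abc}$ with $a\neq b,c$. Moreover $f_{bc}=h_ag_{abc}$. So $G_{bc}$ is the unique element of $S_{\le8}$ with
$$df_{bc}(v_p)+G_{bc}(p)=0\quad\text{for all }p\in\Gamma .$$

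Fix $i$, and write $x=x_i$, $x'=x_i'$, $w=v_x$, $w'=v_{x'}$. Let $\Psi\in\mathbb C^{55}$ have the entries
$$\Psi_{bc}=(df_{bc})_x(w)+G_{bc}(x).$$
By admissibility and the uniqueness just noted, $\Psi$ is killed by the annihilator of $\Sigma$. Hence $\Psi\in\Sigma$. For $b,c\ne i$ we compute
$$\Psi_{bc}=P_i(x)\,\frac{u^i_{bc}+dh_i(w)}{h_b(x)h_c(x)},\qquad
\Psi_{ib}=\frac{P_i(x)}{h_b(x)}\sum_{a\ne i,b}\frac{u^a_{ib}+dh_a(w)}{h_a(x)}.$$
Writing $\Psi/P_i(x)$ in the form (3), we obtain
$$u^i_{bc}+dh_i(w)=h_b(x)h_c(x)\bigl(z_b(c)+z_c(b)\bigr),\tag{4}$$
$$\sum_{a\ne i,b}\frac{u^a_{ib}+dh_a(w)}{h_a(x)}=h_b(x)\bigl(z_i(b)+z_b(i)\bigr).\tag{5}$$
The same equations hold for $x'$ and $w'$, with other functions $\tilde z_b$ of the form (3).

♠ *The planes move parallel to themselves.* Subtracting the two versions of (4) eliminates $u^i_{bc}$. The result is the system of Proposition 4.1 b), with $\kappa=dh_i(w-w')$ and
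$$\alpha_b(c)=h_b(x)h_c(x)z_b(c)-h_b(x')h_c(x')\tilde z_b(c).$$
Since $h_b(x)$ and $h_b(x')$ are nonzero, we get $z_b=\tilde z_b=0$ for $b\ne i$. By (4), the number $u^i_{bc}$ does not depend on $b$ and $c$. We call it $u^i$. For every $i$ we have
$$u^i=-dh_i(w).\tag{6}$$

♠ *Their motion is a homothety.* Put $\sigma=\sum_{a\ne i}(u^a+dh_a(w))/h_a(x)$. Equation (5) now reads
$$\sigma-\frac{u^b+dh_b(w)}{h_b(x)}=\lambda_i+\lambda_i'\,\frac{h_b(x)}{h_b(x')}.$$
Thus there are scalars $\rho,\mu$, and likewise $\rho',\mu'$, such that for all $b\ne i$
$$u^b+dh_b(w)=\rho\,h_b(x)+\mu\,\frac{h_b(x)^2}{h_b(x')},\qquad
u^b+dh_b(w')=\rho'h_b(x')+\mu'\,\frac{h_b(x')^2}{h_b(x)}.$$
Subtract these equations and apply Proposition 4.1 c). We get $\mu=\mu'=0$, together with an equality of linear functionals on $S_{\le1}$:
$$\theta_i(h):=\rho\,h(x)-dh(w)=\rho'h(x')-dh(w').\tag{7}$$
We have $\theta_i(h_b)=u^b$ for $b\ne i$. By (6) this also holds for $b=i$. The $h_b$ span $S_{\le1}$, so $\theta_i=\theta$ does not depend on $i$.

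Write $\theta(h)=\rho_0h(0)-dh(v)$ with $\rho_0\in\mathbb C$ and $v\in\mathbb C^3$. Taking $h=1$ in (7) gives $\rho=\rho'=\rho_0$. It then follows that
$$w=v+\rho_0x,\qquad w'=v+\rho_0x'.$$
At a point $p=p_{abc}$ we have $h_a(0)=-dh_a(p)$. Therefore
$$dh_a(v_p)=-u^a=-\theta(h_a)=dh_a(v+\rho_0p).$$
The same holds for $b$ and $c$, so $v_p=v+\rho_0p$. Hence $\Delta$ is rigid. ∎

### 4.3. The three branches.

**Theorem 4.3.** *The variety $R^{187}_3$ has a point with at least three branches.*

*Proof.* The three choices of $\{x_0,x_0'\}\subset\{o_1,o_2,o_3\}$ give three sets $\Delta_1,\Delta_2,\Delta_3$. By Proposition 4.2 they are rigid of level $9$.

Since $h_b\in Q$, we have
$$\frac1{h_b(o_1)}+\frac1{h_b(o_2)}+\frac1{h_b(o_3)}=0\qquad(1\le b\le10).$$
By (2) this means $\sum_s\Phi(o_s)/P_0(o_s)=0$. So the three sets have the same space $\Sigma$. They therefore have the same equations of degree at most $9$, and the same leading forms.

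Suppose a homothety $\varphi$ maps $\Delta_s$ to $\Delta_t$. The plane $\varphi(H_a)$ is parallel to $H_a$ and contains at least $45$ points of $\Delta_t$.

Assume that $\varphi(H_a)\ne H_a$. It meets each of the $45$ lines $H_b\cap H_c$ with $b,c\ne a$ exactly once. A point of $\Gamma$ on it lies on three of these lines. So it contains at most $15$ points of $\Gamma$, and at most $15+22=37$ points of $\Delta_t$. This is a contradiction.

Thus $\varphi$ preserves every $H_a$. It fixes $\Gamma$ pointwise, so it is the identity and $s=t$. Theorem 3.2 now applies. ∎

## §5. The case $n=9$. Permutation matrices.

We identify $\mathbb A^9$ with the affine space of $4\times4$ matrices whose row and column sums are all $1$. The coordinate in a cell $\alpha$ is denoted by $t_\alpha$. Let $\Gamma$ be the set of the $24$ permutation matrices, and put $\Delta_\tau=\Gamma\setminus\{\tau\}$ for $\tau\in\Gamma$.

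**Theorem 5.1.** *The variety $R^{23}_9$ has a point with at least $24$ branches.*

*Proof.* We check the hypotheses of Theorem 3.2 for the sets $\Delta_\tau$.

♠ *The leading forms.* The polynomials of degree at most $2$ restrict on $\Gamma$ to the matrix coefficients of the representation $\mathbb C^4\otimes\mathbb C^4$ of the symmetric group. This representation contains every irreducible one except the sign. So the restrictions are exactly the functions $f$ with $\sum_p\operatorname{sgn}(p)f(p)=0$.

It follows that $S_{\le2}\to\mathbb C[\Delta_\tau]$ is surjective, and that an element of $S_{\le2}$ vanishing on $\Delta_\tau$ vanishes on $\Gamma$. The set $\Gamma$ spans $\mathbb A^9$ affinely. Hence all the $\Delta_\tau$ have level $2$ and the same leading forms.

♠ *Rigidity.* Let $(v_p)$ be admissible for $\Delta_\tau$. Each $v_p$ is a matrix with zero row and column sums.

Take distinct cells $\alpha,\beta$ in one row or column. Then $t_\alpha t_\beta$ vanishes on $\Gamma$. So there is an affine function $g$ with
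$$g(p)=p_\alpha(v_p)_\beta+p_\beta(v_p)_\alpha\qquad(p\in\Delta_\tau).$$

Twelve permutation matrices satisfy $t_\alpha=t_\beta=0$. They span this affine subspace, by Birkhoff's theorem and because each of the other fourteen cells is used by one of them. They fall into two sets of six, according to the position of the $1$ in the given row or column. In each set the even and the odd matrices have the same sum. So any eleven of the twelve still span.

Hence $g$ is a linear combination of $t_\alpha$ and $t_\beta$. In particular $(v_p)_\alpha$ is constant on $\{p\in\Delta_\tau\mid p_\beta=1\}$.

Let $\beta\neq\alpha$ be in the row of $\alpha$, and let $\beta'\neq\alpha$ be in its column. Two permutation matrices have $p_\beta=p_{\beta'}=1$, and at least one of them lies in $\Delta_\tau$. So all these constants agree. Thus there is a matrix $C$ such that $(v_p)_\alpha=C_\alpha$ whenever $p_\alpha=0$.

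The matrix $v_p-C$ is supported on the cells of $p$. Its entry in such a cell is minus the corresponding row sum of $C$, and also minus the corresponding column sum. Every cell is used by some $p\in\Delta_\tau$. So all row and column sums of $C$ have a common value $-\rho$, and $v_p=C+\rho p$. After a choice of origin in $\mathbb A^9$ this is the required form.

♠ *Homotheties.* Every $t_\alpha$ takes exactly the values $0$ and $1$ on each $\Delta_\tau$. A homothety between two of these sets is therefore either the identity or given by $t_\alpha\mapsto1-t_\alpha$ for all $\alpha$. The second map does not preserve the row sums. ∎

## §6. Degenerate tensors. Secant varieties.

Let $\mathcal X$ be the variety of nonzero decomposable tensors in $E_1\otimes\dots\otimes E_k$, with $k\ge3$, or the variety of nonzero $e$-th powers in $S_eE$, with $e\ge3$. Let $\sigma_r$ be the closure of the image of the sum map
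$$\pi:U=\operatorname{Sym}^r\mathcal X\longrightarrow\sigma_r .$$
It is the cone over the $r$-th secant variety.

In this section all the vector spaces have dimension greater than $r$. The $r$-tuples whose factors are linearly independent in each space form one orbit $U^\circ$ of the product of the general linear groups. The complement of $U^\circ$ has codimension at least two. Thus $\sigma_r$ is an orbit closure. The map $\pi$ is birational by Kruskal's uniqueness theorem [Kr77].

**Proposition 6.1.** *Suppose some fibre of $\pi$ contains an isolated point $u$ and another point $u'$. Then $\sigma_r$ is neither normal nor Cohen–Macaulay.*

*Proof.* The variety $U$ is normal, so $\pi$ lifts to $\tilde\pi:U\to N(\sigma_r)$. By Zariski's main theorem, $\tilde\pi$ is an open immersion on a neighbourhood $U'$ of $u$. Since $U$ is separated and irreducible, $\tilde\pi^{-1}(\tilde\pi(U'))=U'$. So $\tilde\pi(u')\ne\tilde\pi(u)$, and $\sigma_r$ has at least two branches at $\pi(u)$.

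Suppose $\sigma_r$ is Cohen–Macaulay. The conductor $\operatorname{Hom}(\mathbb C[N(\sigma_r)],\mathbb C[\sigma_r])$ then satisfies Serre's condition $(S_2)$. So its zero set in $N(\sigma_r)$ has pure codimension one.

This set contains $\tilde\pi(u)$. Hence some divisor in $U'$ maps into the non-normal locus of $\sigma_r$. But every divisor meets $U^\circ$, and $U^\circ$ maps to the open orbit, which is smooth. This is a contradiction. ∎

The tensors used next are classical examples with several decompositions. For those built from elliptic curves see [CC06].

**Theorem 6.2.** *The variety $\sigma_r$ is neither normal nor Cohen–Macaulay in the following cases:*

*a) Segre varieties with $k\ge3$ factors, for $r\ge5$,*

*b) Veronese varieties of degree $e\ge4$, for $r\ge2e$,*

*c) Veronese varieties of degree $3$, for $r\ge9$.*

*Proof.* a) A general five-dimensional space of $3\times3$ matrices contains exactly six matrices of rank one up to scalars, and any five of them span it. Add $r-5$ diagonal blocks of size one. This gives an $r$-dimensional space $\Pi\subset E_2\otimes E_3$ which has, up to order and scalars, exactly six bases consisting of matrices of rank one.

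Take a tensor whose contraction $E_1^*\to E_2\otimes E_3$ has image $\Pi$, and multiply it by fixed nonzero vectors of $E_4,\dots,E_k$. Its decompositions into $r$ terms correspond to these six bases. So its fibre consists of six points.

b) Let $C\subset\mathbb P^3\subset\mathbb P(E)$ be an elliptic quartic, cut out in $\mathbb P^3$ by quadrics $q_1,q_2$. Let $D$ be a general effective divisor of degree $2e$ on $C$. Let $D'$ be a general member of $|\mathcal O_C(e)(-D)|$.

The curve $C$ is projectively normal. By Riemann–Roch, the $e$-th powers of the $4e$ points of $D+D'$ satisfy one linear relation, and all its coefficients are nonzero. This gives a form with two decompositions of length $2e$.

The decomposition supported on $D$ is isolated if the tangent spaces to $\mathcal X$ at its terms are independent. Equivalently, the double points at $D$ must impose independent conditions on forms of degree $e$. For general $D$ we have
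$$H^1(\mathcal O_C(e)(-2D))=0,\qquad H^1(\mathcal O_C(e-2)(-D))=0,$$
since these are general line bundles of degrees $0$ and $2e-8\ge0$.

The first vanishing lets us prescribe the values and the derivatives along $C$. By the second, the forms $q_1A_1+q_2A_2$ supply arbitrary normal derivatives inside $\mathbb P^3$. Forms that are linear in the remaining coordinates supply the other derivatives.

For $r>2e$, add $r-2e$ powers of new basis vectors to both decompositions. The tangent spaces remain independent. Indeed the old ones have degree at most one in the new vectors, and the new ones have degree at least $e-1\ge2$.

c) A general cubic of rank nine in six variables has exactly two decompositions [COV17]. By generic smoothness, the tangent spaces at the terms of such a decomposition are independent. Nine general points of $\mathbb P^5$ impose independent conditions on quadrics. So we can add variables and terms as in b).

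In each case Proposition 6.1 applies. ∎

## §7. Conclusions.

The non-normal points $Z_L$ found in sections 4 and 5 have the following data.

| $n$ | $d$ | Hilbert function of $Z_L$ | branches of $R^d_n$ |
|---|---|---|---|
| 3 | 187 | $1,3,6,10,15,21,28,36,45,22$ | at least 3 |
| 9 | 23 | $1,9,13$ | at least 24 |

**Theorem 7.1.** *Assume that $n\ge3$ and $d\ge187$, or that $n\ge9$ and $d\ge23$.*

*a) The smoothable component $R^d_n$ is not unibranch, and so it is not normal.*

*b) The same holds for the principal component $C^d_n$ of the variety of commuting matrices.*

*c) The same holds for the orbit closure $\overline{\mathcal O_d}$, for every $d\ge23$.*

*Proof.* Combine Theorems 4.3 and 5.1 with Proposition 1.1. ∎

Together with Fogarty's theorem this determines the dimensions in which normality always holds.

**Corollary 7.2.** *The varieties $R^d_n$ are normal for all $d$ if and only if $n\le2$.*

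**Remark 7.3.** We do not claim that $187$ and $23$ are the smallest possible values. Our argument does not decide whether $R^d_3$ is Cohen–Macaulay, or whether its normalization has rational singularities.
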